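\documentclass[12pt]{amsart}
\usepackage[a4paper]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\wt}{wt}

\title{Full Galois groups of random polynomials in arbitrary boxes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f$ be a random monic integer polynomial of degree $n$ whose coefficient vector is uniform in a box, each side of which contains at least $L\geq 2$ integers. We prove that, given $f(0)\neq 0$, the Galois group of $f$ is the full symmetric group with probability $1-O((nL)^{-c})$. The constants are absolute, and nothing is assumed about the position of the box.

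Bary-Soroker and Goldgraber proved that this probability tends to $1$ as $L\to\infty$, for cubes that are either very large or not too far from the origin. We remove both the growth condition and the condition on the position. The main case is that of a short box with huge coefficients, which is out of reach of the earlier methods even under the Extended Riemann Hypothesis. For irreducibility we obtain the error term $O(n^{-1/2})$ in every box, and this is sharp.
\end{abstract}

\maketitle

\section{Introduction}
Let $I_0,\ldots,I_{n-1}$ be finite intervals of integers, let $\zeta_0,\ldots,\zeta_{n-1}$ be independent with $\zeta_k$ uniform on $I_k$, and let
\begin{equation}\label{eq:model}
    f=X^n+\sum_{k=0}^{n-1}\zeta_kX^k .
\end{equation}
One expects the Galois group $G_f$ to be $S_n$ with high probability. In the \emph{large box model}, $n$ is fixed and $I_k=[-L,L]$ with $L\to\infty$. Here the expectation was confirmed by van der Waerden \cite{vdW}. Gallagher \cite{Gal} bounded the exceptional probability by $O_n(L^{-1/2}\log L)$, and Bhargava \cite{Bha} reached the correct order $O_n(L^{-1})$.

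In the \emph{restricted box model}, all the $I_k$ equal a fixed interval, $n\to\infty$, and one conditions on $f(0)\neq0$. Odlyzko and Poonen \cite{OP} conjectured irreducibility for the interval $\{0,1\}$, and Konyagin \cite{Kon99} excluded factors of degree up to $cn/\log n$. That $A_n\leq G_f$ with high probability was proved by Bary-Soroker and Kozma \cite{BK} when the length of the interval has four distinct prime factors, by Breuillard and Varj\'u \cite{BV} under the Extended Riemann Hypothesis, and by Bary-Soroker, Koukoulopoulos, and Kozma \cite{BKK} when the length is at least $35$. Kogler \cite{Kog} recently proved the Odlyzko--Poonen conjecture unconditionally.

These works do not separate $A_n$ from $S_n$. Bary-Soroker and Goldgraber \cite[Theorems 1.1 and 4.1]{BG} did so for growing intervals. For $I_k=[a+1,a+L]$ they proved that $\PP(G_f=S_n)\to1$ as $L\to\infty$, uniformly in the pairs $(n,a)$ with
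\begin{equation}\label{eq:BG}
    L\geq n^7\qquad\text{or}\qquad |a|\leq \tfrac12e^{n^{1/3}}.
\end{equation}
Blachar, Breuillard, and Kozma \cite{BBK} then treated a fixed interval of more than $e^{12}$ integers, with error term $O(1/\log n)$ for $n$ large in terms of the interval.

All these results in large degree limit the size of the coefficients, and the limitation is built into the methods. For example, if $I_0=\{M!,M!+1\}$, then half of the polynomials have the root $0$ modulo every integer up to $M$, and $M$ may be as large as we like. So reduction to moduli that are bounded in terms of $n$ cannot even exclude linear factors. The Riemann Hypothesis does not help, since it gives information only on primes exceeding a power of $\log|\disc f|$.

We show that the Galois group is nevertheless full in every box.

\begin{theorem}\label{thm:main}
There is an absolute constant $c>0$ with the following property. Let $n\geq1$ and $L\geq2$, let $I_0,\ldots,I_{n-1}$ be any finite intervals containing at least $L$ integers each, and let $f$ be as in \eqref{eq:model}. Then
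\[
    \PP\big(G_f\neq S_n\mid f(0)\neq0\big)\ll (nL)^{-c},
\]
with an absolute implied constant.
\end{theorem}

As $\PP(f(0)=0)\leq 1/L$, this gives the theorem of \cite{BG} without the hypothesis \eqref{eq:BG}, and with a power saving. It also covers bounded $L$. For instance, if $F\in\ZZ[X]$ is \emph{any} monic polynomial of degree $n$, and $g$ is a uniform polynomial of degree less than $n$ with coefficients in $\{0,1\}$, then with probability $1-O(n^{-c})$ the sum $F+g$ either vanishes at $0$ or has Galois group $S_n$. The bound does not depend on $F$.

The passage from irreducibility to $A_n\leq G_f$ in \cite{BKK} uses a single prime and is insensitive to the position of the box. The work therefore lies in the following theorem, from which Theorem~\ref{thm:main} is deduced in \S\ref{sec:main}.

\begin{theorem}\label{thm:two}
In the setting of Theorem~\ref{thm:main}, and with absolute implied constants,
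\begin{align*}
    \PP\big(f\text{ is reducible}\mid f(0)\neq0\big)&\ll n^{-1/2},\\
    \PP\big(\disc f=\square\mid f(0)\neq0\big)&\ll n^{-1/20}\log (2n).
\end{align*}
\end{theorem}

The first bound is sharp, because $f(-1)=0$ has probability of order $n^{-1/2}$ when $I_k=\{0,1\}$. We expect $O(n^{-1/2})$ to be valid in Theorem~\ref{thm:main} as well, but we do not prove this.

For irreducibility, we show that the roots of $f$ away from the unit disc hardly move when the low coefficients change. Each factorization then gives a vector in a space of dimension at most $n$. Since resultants are integers, these vectors are nearly orthogonal when the height is large, so there are few of them. This is an arithmetic analogue of Stein's bound \cite{Ste} on the number of reducible members of a pencil. When the height is small, the top coefficients of a factor can take only few values, and we exclude these modulo $2$.

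For the discriminant we follow \cite{BBK} in looking for a prime $p$ modulo which $f$ has a double root. The obstacle, as explained there, is that $f$ may have further multiple roots in large extensions of $\FF_p$. In \cite{BBK} it is bypassed using the size of the discriminant. We remove it by the polynomial method, and we treat the root $0$ modulo $p$ by a separate $p$-adic argument.

\section{Small boxes}
\subsection{Notation}
We identify the box $\prod I_k$ with the set of polynomials \eqref{eq:model}, and we call it \emph{small} if every $I_k$ has two or three elements. Its position is arbitrary. Until the end of \S\ref{sec:disc}, the box is small and $n$ exceeds a suitable absolute constant. All implied constants are absolute. We put
\[
    \eps=10^{-10},\qquad m_0=\lfloor 0.9n\rfloor,
\]
and we call an event \emph{negligible} if its probability is $O(\exp(-n^{\eps/2}))$.

An \emph{$m$-fibre} is a subset of the box obtained by fixing $\zeta_k$ for all $k\geq m$. It has at least $2^m$ members. The difference of two members has degree less than $m$ and coefficients in $[-2,2]$, so
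\begin{equation}\label{eq:fibre}
    |f(z)-\tilde f(z)|\leq 2m\max(1,|z|)^m .
\end{equation}
Factors are always monic. An irreducible polynomial is \emph{ordinary} if it is neither $X$ nor cyclotomic.

\subsection{Main technical results}
\begin{proposition}\label{prop:irr}
The event that $f$ is reducible and all its irreducible factors are ordinary is negligible.
\end{proposition}

\begin{proposition}\label{prop:disc}
We have $\PP(f(0)\neq0,\ \disc f=\square)\ll n^{-1/20}\log n$.
\end{proposition}

The proofs are given in \S\ref{sec:irr} and \S\ref{sec:disc}. We shall combine them with the following special case of \cite[Proposition 2.4]{BKK}, whose hypotheses involve only the law of $f$ modulo $2$.

\begin{theorem}\label{thm:BKK}
There is an absolute constant $c>0$ with the following property. Let $f=X^n+\sum_{k<n}\zeta_kX^k$ have independent integer coefficients with $\PP(2\mid\zeta_k)\leq 2/3$, and assume that
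\begin{equation}\label{eq:level}
    \sum_{\substack{D\in\FF_2[X],\ D(0)\neq0\\ \deg D\leq 0.51n}}\ \max_{C\in\FF_2[X]}\Big|\PP\big(f\equiv C \bmod (2,D)\big)-2^{-\deg D}\Big|\leq n^{-10}.
\end{equation}
Then $\PP(f\text{ is irreducible and }A_n\not\leq G_f)\ll n^{-c}$.
\end{theorem}

\subsection{Auxiliary results}
For a monic $P\in\ZZ[X]$ of degree $d$, let $h(P)=\sum_{P(\beta)=0}\log\max(1,|\beta|)$ be its logarithmic Mahler measure, and let $\|P\|_1$ be the sum of the absolute values of its coefficients. We have $\|P\|_1\leq 2^de^{h(P)}$, and
\begin{equation}\label{eq:landau}
    h(P)\leq\log\|g\|_1\qquad\text{if } P\mid g,\quad 0\neq g\in\ZZ[X].
\end{equation}
In particular, the values of $h$ on a small box differ by at most $n$. We also use the inequalities of Mahler \cite{Mah} and Dobrowolski \cite{Dob}:
\begin{gather}
    |\disc P|\leq d^de^{(2d-2)h(P)},\label{eq:mahler}\\
    h(P)\gg(\log 2d)^{-3}\qquad\text{if $P$ is ordinary.}\label{eq:dob}
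\end{gather}
Finally, a sum $S$ of $N\geq1$ distinct variables $\zeta_k$ satisfies
\begin{equation}\label{eq:atom}
    \max_a\PP(S=a)\leq\min\big(\tfrac12,\,O(N^{-1/2})\big).
\end{equation}

\subsection{Harmonic analysis over finite rings}
The first lemma is a simple case of the Fourier method of \cite{BKK}.

\begin{lemma}\label{lem:two}
The bound \eqref{eq:level} holds. Moreover, let $1\leq J\leq d\leq n/2$ and $c_1,\ldots,c_J\in\FF_2$. In each $m_0$-fibre, the proportion of $f$ whose reduction modulo $2$ has a divisor of the form $X^d+c_1X^{d-1}+\cdots+c_JX^{d-J}+\cdots$ is at most $ne^{-J/50}$.
\end{lemma}

\begin{proof}
Consider the linear forms $\xi\colon\FF_2[X]\to\FF_2$ that vanish on a nonzero ideal, and let $D_\xi$ generate the largest such ideal. Put $\wt\xi=\#\{k<m_0:\xi(X^k)\neq0\}$. As $|\EE(-1)^{\zeta_k}|\leq1/3$, Fourier inversion gives, in each $m_0$-fibre,
\begin{equation}\label{eq:inv2}
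    \Big|\PP\big(f\equiv C\bmod(2,D)\big)-2^{-\deg D}\Big|\leq 2^{-\deg D}\sum_{\xi\neq0,\ D_\xi\mid D}3^{-\wt\xi}.
\end{equation}
Let $\Sigma_s$ be the sum of $3^{-\wt\xi}$ over the forms with $\deg D_\xi=s$. Two such forms that agree on $1,\ldots,X^{2s-1}$ are equal. For $s\leq0.51n$ we have $2s-m_0\leq0.24s$, and therefore
\begin{equation}\label{eq:Sigma}
    2^{-s}\Sigma_s\leq 2^{-s}(4/3)^{2s}(3/2)^{\max(0,2s-m_0)}\leq e^{-s/50}.
\end{equation}
If $1\leq s\leq\sqrt n$ and $D_\xi(0)\neq0$, then $\xi$ does not vanish on $s$ consecutive powers of $X$. The indices $2s\leq k<m_0$ then contribute at least $\sqrt n/2$ to $\wt\xi$, so for these forms we gain a factor $3^{-\sqrt n/2}$ in \eqref{eq:Sigma}. By \eqref{eq:inv2}, the left side of \eqref{eq:level} is thus $\ll n(3^{-\sqrt n/2}+e^{-\sqrt n/50})$.

A polynomial of degree $s\leq d$ has at most $\max(1,2^{d-s-J})$ multiples of the prescribed form. Hence the proportion in the second assertion is at most
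\[
    \sum_{s=0}^d2^{-d}\Sigma_s\max(1,2^{d-s-J})\leq\sum_{s=0}^de^{-s/50}\max(2^{s-d},2^{-J})\leq ne^{-J/50}.\qedhere
\]
\end{proof}

The second lemma is a crude form of an argument of Konyagin \cite{Kon92}. Sharper versions over finite fields appear in \cite{BV,BBK}.

\begin{lemma}\label{lem:equi}
Let $F\in\ZZ[X]$ be fixed and let $\tilde f=F+\sum_{2n/3\leq k<n}\zeta_kX^k$. Put $\ell=\lfloor n^{1/8}\rfloor$. Let $\mathfrak a,\mathfrak b$ be ideals of finite index in $\ZZ[X]$ such that
\begin{enumerate}
\item $\mathfrak a$ contains $X^q-1$ for some $1\leq q\leq n^{1/7}$ (the unit ideal is allowed), and
\item $\mathfrak b$ has index $N\leq2^\ell$, and $X$ and all $X^i-1$ with $1\leq i\leq n^{1/7}$ are invertible modulo $\mathfrak b$.
\end{enumerate}
Then, for every $C\in\ZZ[X]$,
\[
    \big|\PP(\tilde f\in\mathfrak a,\ \tilde f\in C+\mathfrak b)-N^{-1}\PP(\tilde f\in\mathfrak a)\big|\leq\exp(-n^{1/4}).
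\]
\end{lemma}

\begin{proof}
By Fourier inversion it suffices to prove this bound for $|\EE e^{2\pi i\chi(\tilde f)}|$, where $\chi=\chi_1+\chi_2$, the homomorphisms $\chi_1,\chi_2\colon\ZZ[X]\to\RR/\ZZ$ vanish on $\mathfrak a,\mathfrak b$ respectively, and $\chi_2\neq0$. The homomorphism $\psi(P)=\chi((X^q-1)P)=\chi_2((X^q-1)P)$ is nonzero and vanishes on $\mathfrak b$.

By the pigeonhole principle, $\mathfrak b$ contains nonzero polynomials $P_1=\sum_{i\leq\ell}b_iX^i$ and $P_2=\sum_{i\leq\ell}b_i'X^{i\ell^2}$ with $b_i,b_i'\in\{0,\pm1\}$. Every root of $P_2$ satisfies $|\beta|^{\ell^2}<2$. By \eqref{eq:dob}, an ordinary factor of $P_1$ has a root with $|\beta|^{\ell^2}>2$. So $\Phi=\gcd(P_1,P_2)$ is a product of a power of $X$ and of cyclotomic polynomials of degree at most $\ell$, and hence it is invertible modulo $\mathfrak b$. Write $\Phi=U_1P_1+U_2P_2$ with $U_1,U_2\in\QQ[X]$ and with both terms of degree at most $\ell^3+\ell$.

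Let $\|\cdot\|$ denote the distance to $\ZZ$. Suppose that for some $k$ we have $\|\psi(X^{k+i})\|<1/(\ell+1)$ for all $0\leq i\leq2\ell^3$. Define a $\QQ$-linear form $\Psi$ on polynomials of degree at most $2\ell^3$ by letting $\Psi(X^i)$ be the representative of $\psi(X^{k+i})$ nearest to $0$. Whenever they are defined, $\Psi(X^iP_1)$ and $\Psi(X^iP_2)$ are integers of absolute value less than $1$, so they vanish. Thus $\Psi(X^i\Phi)=0$, and $\psi(X^{k+i}\Phi)=0$, for $0\leq i\leq\ell$. But $1,\ldots,X^\ell$ generate $\ZZ[X]/\mathfrak b$ additively, since $P_1\in\mathfrak b$, and $X^k\Phi$ is invertible. So $\psi=0$, a contradiction.

It follows that any $3\ell^3$ consecutive indices include a $k$ with $\|\chi(X^k)\|\geq1/(2\ell+2)$. Since $|\EE e^{2\pi i\theta\zeta_k}|\leq1-\|\theta\|^2$, we get $|\EE e^{2\pi i\chi(\tilde f)}|\leq\exp(-c'n/\ell^5)$ for an absolute $c'>0$, which is enough.
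\end{proof}

\section{Irreducibility}\label{sec:irr}
\subsection{Small factors}
We call $f$ \emph{rough} if each of its irreducible factors $A$ is ordinary and satisfies $(1+h(A))\deg A>n^{1-\eps}$. The next lemma follows \cite{Kon99,BV}.

\begin{lemma}\label{lem:small}
The event that $f$ has an ordinary factor $A$ with $(1+h(A))\deg A\leq n^{1-\eps}$ is negligible.
\end{lemma}

\begin{proof}
Let $d\leq n^{1-\eps}$ and $a=n^{1-\eps}/d$. Suppose that $A\neq\tilde A$ are irreducible of degree $d$ with $h(A),h(\tilde A)\leq a$. Applying \eqref{eq:mahler} to $A\tilde A$ gives $0<|\Res(A,\tilde A)|\leq(2de^{4a})^d$. If $A\equiv\tilde A\bmod N$, then $N^d$ divides this resultant. So these polynomials are distinct modulo $\lfloor2de^{4a}\rfloor+1$, and there are $\exp(O(n^{1-\eps}\log n))$ possible factors in all.

Fix one of them, $A$, with a root $\beta$. If a prime $q$ satisfies $\QQ(\beta^q)\neq\QQ(\beta)$ and $q\nmid N$, then $\QQ(\beta^{Nq})\neq\QQ(\beta^N)$, as otherwise $\QQ(\beta^q)$ would contain $\beta^N$ and hence $\beta$. So there are at most $\log_2n$ such primes, and we can choose a prime $q\in[\log^5n,2\log^5n]$ with $\QQ(\beta^q)=\QQ(\beta)$. The minimal polynomial of $\beta^q$ has measure $qh(A)>\log(2n)$, by \eqref{eq:dob}. By \eqref{eq:landau}, given the other coefficients, at most one choice of $(\zeta_k)_{q\mid k}$ makes $f(\beta)=0$. Thus $\PP(A\mid f)\leq2^{-n/q}$, and the union bound finishes the proof.
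\end{proof}

\subsection{Roots outside the unit disc}
Put $\lambda=n^{\eps-1}$ and $j=\lceil0.94n\rceil$. We call $f$ \emph{separated} if there is an $r\in[e^\lambda,e^{2\lambda}]$ such that
\begin{enumerate}[label=(S\arabic*)]
\item\label{S1} $|f(z)|\geq|z|^{0.97n}$ on the circle $|z|=r$, and
\item\label{S2} the function $u(z)=2f(z)/z^j$ maps each connected component of the set $\{z:|z|>r,\ |u(z)|<1\}$ biholomorphically onto the unit disc.
\end{enumerate}
Each component then contains exactly one root $\alpha$ of $f$, and we denote it by $\Omega_\alpha$.

\begin{lemma}\label{lem:sep}
The event that $f$ is not separated is negligible.
\end{lemma}

\begin{proof}
Put $b=\lceil2/\lambda\rceil$, so that $|w|^b>7$ for $|w|\geq e^\lambda$. For such a $w$, two different choices of the $\zeta_k$ with $k\geq0.99n$ and $b\mid k$ give values of $f(w)$ at distance at least $\frac23|w|^{0.99n}$. There are $\gg n^\eps$ such indices. Hence, outside a negligible event, $|f(w)|\geq\frac13|w|^{0.99n}$ at all the $O(n^8)$ points of a fixed $n^{-4}$-net of the annulus $e^\lambda\leq|w|\leq e^{2\lambda}$.

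For such an $f$, choose a circle $|z|=r$ in the annulus at distance at least $n^{-3}$ from all the roots. If $z$ is on the circle and $w$ is the nearest point of the net, then $|f(w)|\leq(1+1/n)^n|f(z)|$, so $|f(z)|\gg|z|^{0.99n}$. Let $m_1=\lfloor0.96n\rfloor$. By \eqref{eq:fibre}, the whole $m_1$-fibre of $f$ satisfies \ref{S1} with this $r$. It remains to show that the failure of \ref{S2} is negligible in any such fibre.

For $j\leq i\leq m_1$ and $0<T\leq3$, let
\[
    U_i(T)=\{z:|z|>r,\ |f(z)|<T|z|^i\},
\]
and let $\kappa_i(T)$ be the number of critical points of $f/z^i$ in $U_i(T)$, with multiplicity. The set $U_i(T)$ is bounded, and its closure avoids $|z|=r$. So $f/z^i$ maps each component properly onto the disc of radius $T$. No Jordan curve in $U_i(T)$ surrounds the origin, because $|f/z^n|<1$ on such a curve while $f/z^n=1$ at infinity. By the maximum principle, the components are therefore simply connected. The Riemann--Hurwitz formula gives
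\[
    \kappa_i(T)=\#\{\text{roots of $f$ in $|z|>r$}\}-\#\{\text{components of }U_i(T)\},
\]
with roots counted with multiplicity. Let $i+b\leq m_1$. We have $U_i(5/2)\subseteq U_{i+b}(1/2)$. Every component of the larger set contains a root, and hence a component of the smaller set. So $\kappa_i(5/2)\leq\kappa_{i+b}(1/2)$.

Changing $\zeta_i$ adds to $f/z^i$ an integer in $[-2,2]$, and does not move its critical points. The open discs of radius $1/2$ about these integers are disjoint. So the sum of $\kappa_i(1/2)$ over the two or three values of $\zeta_i$ is at most the value of $\kappa_i(5/2)$ at any one of them. Therefore
\[
    \EE\,\kappa_i(1/2)\leq\tfrac12\,\EE\,\kappa_{i+b}(1/2).
\]
Starting from $i=j$, this can be iterated $\gg n^\eps$ times. As $\kappa_i(T)\leq n$, the event $\kappa_j(1/2)>0$ is negligible. Finally, $\kappa_j(1/2)=0$ implies \ref{S2}.
\end{proof}

\begin{lemma}\label{lem:frozen}
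Let $f_0$ be separated, with associated $r$, $u$, and $\Omega_\alpha$, and let $f$ belong to the $m_0$-fibre of $f_0$. Then $f$ has exactly one root $\alpha_f$ in each $\Omega_\alpha$, and this root is simple. Every $z$ with $|z|\geq r$ and $|f(z)|\leq1$ lies in some $\Omega_\alpha$ and satisfies
\[
    |u(z)|\leq|\alpha|^{-n/60},\qquad z=\alpha e^\eta\ \text{ with }\ |\eta|\leq3|\alpha|^{-n/60}\log|\alpha|\leq\tfrac12\log|\alpha|.
\]
\end{lemma}

\begin{proof}
For $|z|\geq r$, \eqref{eq:fibre} gives
\[
    2\big(|f(z)-f_0(z)|+1\big)|z|^{-j}\leq|z|^{-n/30}\leq\tfrac16 .
\]
If also $|f(z)|\leq1$, then $|u(z)|\leq|z|^{-n/30}\leq1/6$, so $z$ lies in some $\Omega_\alpha$. Rouch\'e's theorem on the curve $|u|=1/2$ in $\Omega_\alpha$ now gives the first assertion. A branch of the logarithm of the inverse of $u|_{\Omega_\alpha}$ has positive real part on the unit disc. By Carath\'eodory's inequality, $z=\alpha e^\eta$ with
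\[
    |\eta|\leq\frac{2|u(z)|}{1-|u(z)|}\log|\alpha|\leq3|u(z)|\log|\alpha|.
\]
In particular $|z|\geq|\alpha|^{1/2}$, so $|u(z)|\leq|\alpha|^{-n/60}$.
\end{proof}

\subsection{Factorizations of large height}
We call $f$ \emph{bad} if it is reducible, rough, and separated. By Lemmas~\ref{lem:small} and~\ref{lem:sep}, Proposition~\ref{prop:irr} amounts to showing that being bad is negligible.

For each bad $f$, fix a factorization $f=A_fB_f$ with $A_f$ irreducible and $\delta=\deg A_f/n\leq1/2$. List the roots of $f$ with multiplicity. Give the weight $s_f(\beta)=1-\delta$ to the roots of $A_f$ and the weight $s_f(\beta)=-\delta$ to those of $B_f$. The weights sum to zero. For $\theta\geq0$, put
\[
    W_\theta(f)=\sum_{\log|\beta|>\theta}s_f(\beta)^2\log|\beta|.
\]
Since $W_0(f)=(1-\delta)^2h(A_f)+\delta^2h(B_f)$, we have
\begin{equation}\label{eq:W}
    h(A_f)\leq4W_0(f),\qquad \delta^2h(f)\leq W_0(f)\leq h(f).
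\end{equation}

\begin{lemma}\label{lem:gram}
Let $m\leq n^{1-2\eps}$, $\theta\geq2\lambda$, and $1\leq V\leq Y\leq nV$. Let $R\leq n$ and $k$ be positive integers such that
\[
    \binom{R+k}{k}\tau^{2k}\leq\frac12,\qquad\text{where}\quad\tau=\frac{120\,(9mY+3n\log n)}{nV}.
\]
Then an $m$-fibre contains at most $n^{O(k)}$ bad polynomials that satisfy $W_0(f)\leq Y$ and $W_\theta(f)\geq V$ and have at most $R$ roots with $\log|\beta|>\theta/2$.
\end{lemma}

\begin{proof}
It suffices to bound the size $N$ of the set $\mathcal S$ of such polynomials with a given $\delta$. Distinct members of $\mathcal S$ are coprime. Indeed, a common irreducible factor $A$ divides their difference, so $(1+h(A))\deg A\leq m(1+\log2m)$ by \eqref{eq:landau}, contrary to roughness.

By \eqref{eq:W}, all roots of members of $\mathcal S$ have modulus at most $H=\exp(n^2Y)$. Put $\rho=(3H)^{-n^2}$. The resultant of two distinct members is a nonzero integer, so their roots are at distance at least $(2H)^{1-n^2}\geq2\rho$. Let $\sigma_\beta$ be the uniform probability measure on the circle $|z-\beta|=\rho$. For $f\in\mathcal S$, put
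\[
    \nu_f=\sum_\beta s_f(\beta)\sigma_\beta,\qquad \psi_f(z)=-\int\log|z-w|\,d\nu_f(w)=-\sum_\beta s_f(\beta)\log\max(\rho,|z-\beta|).
\]
Write $\langle\phi,\psi\rangle=\frac1{2\pi}\int_{\mathbb C}\nabla\phi\cdot\nabla\psi$. Since $\nu_f$ has total mass zero, $\nabla\psi_f$ is square integrable. Green's formula gives $\langle\phi,\psi_f\rangle=\int\phi\,d\nu_f$, both for compactly supported Lipschitz functions $\phi$ and for $\phi=\psi_{\tilde f}$. Let $\Gamma(f,\tilde f)=\langle\psi_f,\psi_{\tilde f}\rangle$ be the Gram matrix.

We first bound $\Gamma$ from above. On the diagonal,
\begin{equation}\label{eq:diag}
    \Gamma(f,f)\leq n^2\log(1/\rho)\leq2n^6Y.
\end{equation}
For $f=AB$ different from $\tilde f=\tilde A\tilde B$, the mean value property gives
\begin{multline*}
    \Gamma(f,\tilde f)=-(1-\delta)^2\log|\Res(A,\tilde A)|-\delta^2\log|\Res(B,\tilde B)|\\
    +\delta(1-\delta)\big(\log|\Res(A,\tilde B)|+\log|\Res(B,\tilde A)|\big).
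\end{multline*}
All four logarithms are nonnegative. For $P\mid f$, evaluating $\tilde f-f$ at the roots of $P$ and using \eqref{eq:fibre} gives $\log|\Res(P,\tilde f)|\leq mh(P)+n\log n$. So, by \eqref{eq:W},
\begin{equation}\label{eq:offdiag}
\begin{split}
    |\Gamma(f,\tilde f)|&\leq\log|\Res(A,\tilde f)|+\log|\Res(\tilde A,f)|+\delta^2\log|\Res(B,\tilde f)|\\
    &\leq9mY+3n\log n.
\end{split}
\end{equation}

Next we bound $\Gamma$ from below by a matrix of small rank. Fix $f_0\in\mathcal S$, with its $r$, $u$, and $\Omega_\alpha$. Let $\mathcal R$ be the set of its roots with $|\alpha|>r$ and $\log|\alpha|>\theta/2$. For $\alpha\in\mathcal R$, put $\mu_\alpha=\frac n{60}\log|\alpha|$, and let $\phi_\alpha=\min(\mu_\alpha,-\log|u|)$ on $\Omega_\alpha$ and $\phi_\alpha=0$ elsewhere. These functions are orthogonal, and $\langle\phi_\alpha,\phi_\alpha\rangle=\mu_\alpha$ by conformal invariance.

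If $\beta$ is a root of $f\in\mathcal S$, then $|f|\leq\rho(3H)^n\leq1$ on the disc $|z-\beta|\leq\rho$. By Lemma~\ref{lem:frozen}, either this disc lies in $|z|<r$, or $\beta=\alpha_f$ for some $\alpha$ and the disc lies in the part of $\Omega_\alpha$ where $|u|\leq|\alpha|^{-n/60}$. Hence $\langle\phi_\alpha,\psi_f\rangle=\mu_\alpha s_f(\alpha_f)$. The Gram matrix of the projections of the $\psi_f$ to the span of the $\phi_\alpha$ is therefore
\[
    \Gamma_0(f,\tilde f)=\sum_{\alpha\in\mathcal R}\mu_\alpha\,s_f(\alpha_f)\,s_{\tilde f}(\alpha_{\tilde f}).
\]
It has rank at most $R$, and $0\preceq\Gamma_0\preceq\Gamma$ as quadratic forms. Each root $\beta$ of $f$ with $\log|\beta|>\theta$ equals $\alpha_f$ for some $\alpha\in\mathcal R$ with $\log|\alpha|\geq\frac12\log|\beta|$. Thus $\Gamma_0(f,f)\geq nV/120$.

We finish with the standard bound for nearly orthogonal vectors, cf.\ \cite{Alon}. Divide $\Gamma$ and $\Gamma_0$ by $nV/120$ and raise each entry to the power $k$, obtaining matrices $M$ and $M_0$. By Schur's product theorem $0\preceq M_0\preceq M$, and $M_0$ has rank at most $\binom{R+k}k$. By \eqref{eq:diag} and \eqref{eq:offdiag},
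\begin{align*}
    N^2\leq(\operatorname{tr}M_0)^2&\leq\binom{R+k}k\operatorname{tr}(M_0^2)\leq\binom{R+k}k\operatorname{tr}(M^2)\\
    &\leq\binom{R+k}k\big(N(240n^6)^{2k}+N^2\tau^{2k}\big).
\end{align*}
The last term contributes at most $N^2/2$, so $N\leq n^{O(k)}$.
\end{proof}

\begin{lemma}\label{lem:height}
Outside a negligible event, every bad $f$ satisfies
\begin{equation}\label{eq:height}
    \deg A_f\geq n^{1-5\eps},\qquad h(f)\leq n^{12\eps},\qquad\sum_{\substack{A_f(\beta)=0\\ \log|\beta|>n^{-0.9}}}\log|\beta|\leq4800\log n .
\end{equation}
\end{lemma}

\begin{proof}
Consider first the bad $f$ with $W_0(f)>n^{3\eps}$. Each has $Y/2<W_0(f)\leq Y$ for a power of two $Y\geq n^{3\eps}$. Only $O(\log n)$ values of $Y$ occur, by \eqref{eq:W} and because $h(f)$ varies by at most $n$. Note that $W_{2\lambda}(f)\geq W_0(f)-2n^\eps\geq Y/4$. We apply Lemma~\ref{lem:gram} with
\[
    m=\lfloor n^{1-2\eps}\rfloor,\quad\theta=2\lambda,\quad V=Y/4,\quad R=n,\quad k=\lceil n^{1-3\eps}\rceil.
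\]
Its hypothesis holds, as $\tau\ll n^{-2\eps}$ and $\binom{n+k}k\leq(6n^{3\eps})^k$. These $f$ thus form a proportion at most $n^{O(k)}2^{-m}$ of each $m$-fibre, which is negligible.

Now let $W_0(f)\leq n^{3\eps}$. By \eqref{eq:W} and roughness, $\delta\geq n^{-4\eps}/5$ and $h(f)\leq25n^{11\eps}$. This gives the first two bounds in \eqref{eq:height}. We apply Lemma~\ref{lem:gram} again, with
\[
    m=\lfloor n^{1-3\eps}\rfloor,\quad\theta=n^{-0.9},\quad Y=n^{3\eps},\quad V=1200\log n,\quad R=k=\lceil2n^{0.9+12\eps}\rceil.
\]
Here $\tau\leq1/3$ and $\binom{2k}k\leq4^k$, and again $n^{O(k)}2^{-m}$ is negligible. The remaining $f$ have $W_\theta(f)<1200\log n$, which gives the third bound.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:irr}}
Fix an $m_0$-fibre, and let $\mathcal S$ be the set of its bad members that satisfy \eqref{eq:height}. We must show that $\mathcal S$ is a negligible proportion of the fibre. We may assume that it is nonempty, and we fix $f_0\in\mathcal S$.

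Let $f\in\mathcal S$ and $A=A_f=X^d+c_1X^{d-1}+\cdots+c_d$. Let $N(t)$ be the number of roots of $A$ with $\log|\beta|>1/t$. As $t$ runs over the powers of two in $[n^{0.8},n^{0.9}]$, \eqref{eq:height} gives $\sum_tN(t)/t\leq9600\log n$. There are at least $0.1\log n$ terms, so we can choose $t$ with $N(t)\leq10^5t$. Put
\[
    y=e^{1/t},\qquad J=\Big\lfloor\frac{t\log n}{20}\Big\rfloor,
\]
so that $y^J\leq n^{1/20}$ and $J\leq d$. We claim that, for a given $t$, the vector $(c_1,\ldots,c_J)$ takes at most $e^{J/100}$ values as $f$ varies. Granting this, Lemma~\ref{lem:two} bounds the proportion of $f$ with given $t$ and $d$ by $ne^{-J/100}$. Since $J\geq n^{0.8}$, the proposition follows.

To prove the claim we use the power sums $T_k=\sum_i\beta_i^k$ of the roots $\beta_1,\ldots,\beta_d$ of $A$, as in Boyd's enumeration of polynomials of small measure \cite{Boyd}. We estimate them by the energy argument familiar from equidistribution theorems such as \cite{Bilu}. Put $z_i=\beta_i/y$ if $|\beta_i|\leq y$, and $z_i=y/\overline{\beta_i}$ otherwise. Using $|1-z\overline w|\geq|z-w|$ for $|z|,|w|\leq1$, one finds in each case that
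\[
    |1-z_i\overline{z_l}|\geq\frac{|\beta_i-\beta_l|}{y\max(1,|\beta_i|/y)\max(1,|\beta_l|/y)}.
\]
Let $x=1-1/n$. We have $|1-xw|\geq\sqrt x\,|1-w|$ for $|w|\leq1$, and $|\disc A|\geq1$. Hence
\begin{align*}
    \sum_{k\geq1}\frac{x^k}k\Big|\sum_iz_i^k\Big|^2&=-\sum_{i,l}\log|1-xz_i\overline{z_l}|\\
    &\leq d\log n+\frac{d^2}2\log\frac1x+\frac{d^2}t+2d\,h(A)\ll n^{1.2}.
\end{align*}

By Lemma~\ref{lem:frozen}, the roots of $A$ with $|\beta|>y$ are the $\alpha_f$, where $\alpha$ runs over a set $\mathcal A$ of at most $10^5t$ roots of $f_0$ with $\log|\alpha|>1/(2t)$. The polynomial $f_0$ has at most $2tn^{12\eps}$ such roots. So the number of possible sets $\mathcal A$ is at most
\[
    \big(2en^{12\eps}/10^5\big)^{10^5t}\leq e^{0.003J}.
\]
Put $P_k=\sum_{\alpha\in\mathcal A}(\alpha^k-y^{2k}\overline\alpha^{\,-k})$. If each $\alpha$ is replaced by $\alpha_f$, this sum becomes exactly $T_k-y^k\sum_iz_i^k$. For $k\leq J$, Lemma~\ref{lem:frozen} shows that the replacement changes each term by $O(n|\alpha|^{J-n/60}y^{2J}\log|\alpha|)$, which is $O(n^{-2})$. Since $x^k\geq1/2$ and $y^{2k}\leq n^{0.1}$ for $k\leq J$, we conclude that
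\[
    \sum_{k\leq J}\frac{|T_k-P_k|^2}k\ll n^{1.3}.
\]

Let $w_k=\lfloor(T_k-\operatorname{Re}P_k)/k+1/2\rfloor$. Then $|w_k|\leq2|T_k-P_k|/k$, so
\[
    \sum_{k\leq J}k|w_k|\leq\sum_{k\leq J}kw_k^2\ll n^{1.3}.
\]
Such an integer vector $(w_k)$ is encoded by two partitions of integers of size $O(n^{1.3})$, so there are $\exp(O(n^{0.65}))$ possibilities. By Newton's identity $T_k+c_1T_{k-1}+\cdots+c_{k-1}T_1+kc_k=0$, the numbers $T_1,\ldots,T_{k-1}$ determine $c_1,\ldots,c_{k-1}$ and the class of $T_k$ modulo $k$. Then $P_k$ and $w_k$ determine $T_k$. So $\mathcal A$ and $(w_k)$ determine $(c_1,\ldots,c_J)$, and the claim follows. \qed

\section{Square discriminant}\label{sec:disc}
Let $\calP$ be the set of primes in $[n^{20},\exp(n^{1/20})]$, and let $k_0=\lceil n/2\rceil$. We refer to the $\zeta_k$ with $k<k_0$ as the \emph{low coefficients}. A nonzero element of $\overline{\FF}_p$ is \emph{short} if its multiplicative order is at most $n^{1/7}$, and \emph{long} otherwise. There are at most $n^{2/7}$ short elements.

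\subsection{The root zero}
Let $v_p$ and $|\cdot|$ be the valuation and the absolute value on $\mathbb C_p$. Let $Z$ be the multiset of roots of $f$ with $|\alpha|<1$, and put
\[
    \omega_p(f)=\sum_{\alpha\in Z}v_p(f'(\alpha)).
\]
This is the valuation of the discriminant of $\prod_{\alpha\in Z}(X-\alpha)\in\ZZ_p[X]$, so it is an integer or $\infty$. The following is a $p$-adic counterpart of Lemma~\ref{lem:sep}.

\begin{lemma}\label{lem:zero}
Outside a negligible event, either $f(0)=0$, or the following holds for all $p\in\calP$: the function $\omega_p$ is finite and constant on the set of polynomials in the box with the same low coefficients as $f$.
\end{lemma}

\begin{proof}
It suffices to bound the exceptional probability for one $p\in\calP$ by $O(n2^{-n/10})$. Put $i_0=\lceil n/10\rceil$ and $i_1=\lfloor n/5\rfloor$. The size $d$ of $Z$ is the order of vanishing of $f\bmod p$ at $0$, so $\PP(d\geq i_0)\leq2^{-i_0}$. We condition on the $\zeta_k$ with $k<i_0$, and we may assume that $f(0)\neq0$ and $1\leq d<i_0$.

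For $\alpha\in Z$ and $i\geq i_0$, define $\rho_i(\alpha)$ by
\[
    \prod_{\beta\in Z}\max\big(\rho_i(\alpha),|\alpha-\beta|\big)=|\alpha|^i .
\]
As $i>d$, we have $0<\rho_{i+1}(\alpha)<\rho_i(\alpha)<|\alpha|$. For $0<|z|<1$ we have
\[
    |f(z)|\leq\prod_{\beta\in Z}\max(|z-\alpha|,|\alpha-\beta|),
\]
with equality when $\alpha$ is a root nearest to $z$. If $|f(z)|\leq|z|^i$, then such a root satisfies $|z-\alpha|<|z|$, and so $|\alpha|=|z|$. It follows that the set $\{0<|z|<1:|f(z)|<|z|^i\}$ is the union of the open discs $|z-\alpha|<\rho_i(\alpha)$. The same holds for the weak inequality and the closed discs.

Let $\kappa_i$ and $\kappa_i^+$ be the numbers of critical points of $f/z^i$ in these two sets, with multiplicity. On each of the discs, $f/z^i$ is a convergent power series. If it has $s$ zeros there, then $1\leq s<p$, and the Newton polygon shows that its derivative has $s-1$ zeros there. So $\kappa_i$ equals $d$ minus the number of maximal open discs, and $\kappa_i^+$ equals $d$ minus the number of maximal closed discs. Since $\rho_{i+1}(\alpha)<\rho_i(\alpha)$, this gives $\kappa_{i+1}^+\leq\kappa_i$.

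Changing $\zeta_{i+1}$ adds a $p$-adic unit to $f/z^{i+1}$. So the sum of $\kappa_{i+1}$ over the values of $\zeta_{i+1}$ is at most $\kappa_{i+1}^+$. Hence $\EE\kappa_{i+1}\leq\frac12\EE\kappa_i$, and $\PP(\kappa_{i_1}>0)\ll n2^{-n/10}$.

Suppose that $\kappa_{i_1}=0$. Each open disc then contains a single simple root, so $|\alpha|^{i_1}=\rho_{i_1}(\alpha)|f'(\alpha)|$. Thus $|f'(\alpha)|>|\alpha|^{n/5}$ for all $\alpha\in Z$. If $\tilde f\equiv f\bmod X^{k_0}$, then $|\tilde f'(\alpha)|=|f'(\alpha)|$ and $|\tilde f(\alpha)|<|f'(\alpha)|^2$. By Hensel's lemma, $\tilde f$ has a root $\tilde\alpha$ with $|\tilde\alpha-\alpha|<|f'(\alpha)|=|\tilde f'(\tilde\alpha)|$. These $d$ roots are distinct, because $|\alpha-\beta|\geq|f'(\alpha)|$ for $\beta\neq\alpha$. So they are all the roots of $\tilde f$ in the open unit disc, and $\omega_p(\tilde f)=\omega_p(f)<\infty$.
\end{proof}

\subsection{A second multiple root}
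The interpolation in the next proof is in the spirit of the bound of Ellenberg, Solymosi, and Zahl \cite{ESZ} for tangencies between plane curves.

\begin{lemma}\label{lem:second}
Condition on the low coefficients. Let $p\in\calP$, and let $C\in\FF_p[X]$ be either $1$ or $(X-a)^2$ with $a\in\FF_p$ long. The probability that $f\bmod p$ is divisible by $C$ and has a multiple root $\beta\in\overline{\FF}_p$ with $\beta\,C(\beta)\neq0$ is $O(n^{-1/7}p^{-\deg C})$.
\end{lemma}

\begin{proof}
We work modulo $p$. Note that the error term in Lemma~\ref{lem:equi} is less than $p^{-10}$.

Let $\beta$ be short, of order $q$. The sum of the $\zeta_k$ with $k\geq k_0$ and $q\mid k$ ranges over an interval shorter than $p$. So \eqref{eq:atom} gives $\PP(f(\beta)=0)\ll(q/n)^{1/2}\leq n^{-3/7}$. We apply Lemma~\ref{lem:equi} with $\mathfrak a$ the kernel of evaluation at $\beta$ and $\mathfrak b=(p,C)$. The short elements thus contribute $O(n^{2/7-3/7}p^{-\deg C})$ in total. From now on we use Lemma~\ref{lem:equi} only with $\mathfrak a=(1)$.

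Let $b=\lceil6\log_2p\rceil$, and write $f=F+g$ with $g=\sum_{k_0\leq k<k_0+b}\zeta_kX^k$. Then $F$ and $g$ are independent, and $g$ is uniform on at least $p^6$ values, which are distinct modulo $p$. Sort these values by their class modulo $C$, and cut each class into groups of size $n^6$. At most $n^6p^2$ values are left over, and their total probability is at most $p^{-3}$. So we may condition on $g$ lying in a given group $\mathcal G$. The event $C\mid f$ now depends only on $F$. By Lemma~\ref{lem:equi}, its probability is at most $2p^{-\deg C}$.

Let $\mathcal Z$ be the set of nonzero elements of $\overline{\FF}_p$ at which two members of $\mathcal G$ agree. It has at most $n^{12}b\leq n^{13}$ elements, each of degree less than $b$ over $\FF_p$. Let $\beta\in\mathcal Z$ be long with $C(\beta)\neq0$, and let $P$ be its minimal polynomial. The ideal $(p,CP)$ has index $\exp(O(n^{1/10}))$, so Lemma~\ref{lem:equi} gives $\PP(CP\mid f)\leq2p^{-1-\deg C}$. As $p\geq n^{20}$, the contribution of these $\beta$ is acceptable.

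It remains to treat $\beta\notin\mathcal Z\cup\{0\}$. There is a nonzero $Q\in\FF_p[x,y,z]$, of degree less than $n^4$ in each variable, such that
\[
    Q(X,-g,-g')=0\qquad\text{for all }g\in\mathcal G.
\]
Indeed, this is a system of at most $3n^5\cdot n^6$ linear equations in $n^{12}$ unknowns. Every multiple root of $F+g$ is a root of $Q(X,F,F')$, which has degree at most $3n^5$. Also, a given $\beta\notin\mathcal Z\cup\{0\}$ is a root of $F+g$ for at most one $g\in\mathcal G$. So, if $Q(X,F,F')\neq0$, at most a proportion $3/n$ of the $g\in\mathcal G$ give such a multiple root. This case contributes at most $6n^{-1}p^{-\deg C}$.

Finally, choose a long $x_0\in\FF_p$ with $C(x_0)\neq0$ such that the polynomial $Q(x_0,y,z)$ is nonzero. If $Q(X,F,F')=0$, then $(F(x_0),F'(x_0))$ is one of its at most $2n^4p$ zeros in $\FF_p^2$. By Lemma~\ref{lem:equi} with $\mathfrak b=(p,(X-x_0)^2C)$, this case contributes at most $4n^4p^{-1-\deg C}$.
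\end{proof}

\subsection{Proof of Proposition~\ref{prop:disc}}
We condition on the low coefficients. By Lemma~\ref{lem:zero}, we may assume that $\omega_p=\omega_p(f)$ is a fixed integer for each $p\in\calP$. Recall that $v_p(\disc f)=\sum v_p(f'(\alpha))$, summed over all the roots. Those that reduce to simple roots modulo $p$ contribute nothing.

Suppose that $\omega_p$ is odd for some $p\in\calP$. By Lemma~\ref{lem:second} with $C=1$, we have $v_p(\disc f)=\omega_p$ with probability $1-O(n^{-1/7})$, and we are done. So we assume that all the $\omega_p$ are even.

For $p\in\calP$ and an integer $1\leq a<p$ that is long modulo $p$, let $E_{p,a}$ be the event that $a$ is a root of $f\bmod p$ of multiplicity exactly $2$ and $p^2\nmid f(a)$. In this event, the two roots that reduce to $a$ are the roots of an Eisenstein quadratic in $X-a$ over $\ZZ_p$. They contribute $1$ to $v_p(\disc f)$. So $v_p(\disc f)=\omega_p+1$ is odd, unless $f\bmod p$ has a multiple root other than $0$ and $a$. By Lemma~\ref{lem:second},
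\[
    \PP(\disc f=\square\text{ and some $E_{p,a}$ occurs})\ll n^{-1/7}\sum_{p\in\calP}\frac1p\ll n^{-1/7}\log n .
\]

The event $E_{p,a}$ is a union of classes modulo $(p^2,(X-a)^3)$, of density $\pi_{p,a}=p^{-2}(1-1/p)^2$. These ideals are pairwise comaximal. By Mertens' theorem,
\[
    \Lambda:=\sum_{p,a}\pi_{p,a}=\tfrac1{20}\log n-\log\log n+O(1).
\]
Let $K=2\lceil\log^2n\rceil$. There are $\exp(O(Kn^{1/20}))$ intersections of at most $K$ of the events, and each is defined modulo an ideal of index $\exp(O(Kn^{1/20}))$. By Lemma~\ref{lem:equi}, their probabilities equal the products of the corresponding densities, with a total error of $O(1/n)$. We apply Bonferroni's inequalities to the $E_{p,a}$, and then to independent events with probabilities $\pi_{p,a}$. This gives
\[
    \PP(\text{no $E_{p,a}$ occurs})\leq\prod_{p,a}(1-\pi_{p,a})+\frac{\Lambda^{K+1}}{(K+1)!}+O\Big(\frac1n\Big)\ll n^{-1/20}\log n,
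\]
as required. \qed

\section{Proof of the main theorems}\label{sec:main}
An interval of at least two integers is a disjoint union of intervals of two or three integers. So every box in Theorem~\ref{thm:main} is a disjoint union of small boxes. Our bounds are uniform over small boxes, and hence they pass to the union by averaging. Since $\PP(f(0)\neq0)\geq1/2$, conditioning on this event costs at most a factor of $2$.

\subsection{Proof of Theorem~\ref{thm:two}}
We may assume that $n$ is large and that the box is small. The second bound is Proposition~\ref{prop:disc}. For the first, by Proposition~\ref{prop:irr}, only the cyclotomic factors $\Phi_q$ remain.

Let $d=\varphi(q)\leq n$, so that $q\leq2d^2$, and let $S_i$ be the sum of the $\zeta_k$ with $k\equiv i\bmod q$. The condition $\Phi_q\mid f$ determines $S_0,\ldots,S_{d-1}$ in terms of the other $S_i$. By \eqref{eq:atom}, the probability of a cyclotomic factor is at most
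\[
    \sum_{d\leq\log^2n}2d^2\Big(O\Big(\frac d{\sqrt n}\Big)\Big)^d+\sum_{d>\log^2n}2d^2\,2^{-d}\ll n^{-1/2}.
\]
This completes the proof. \qed

\subsection{Theorem~\ref{thm:two} implies Theorem~\ref{thm:main}}
By Lemma~\ref{lem:two}, Theorem~\ref{thm:BKK} applies to every small box when $n$ is large. If $f$ is irreducible, $A_n\leq G_f$, and $\disc f$ is not a square, then $G_f=S_n$. Together with Theorem~\ref{thm:two}, this gives $\PP(G_f\neq S_n\mid f(0)\neq0)\ll n^{-c'}$ for an absolute $c'>0$. This proves the theorem for $L<n^{20}$.

For $L\geq n^{20}$ we use the classical sieve argument of \cite{vdW,Gal}, in a form that is plainly independent of the position of the box. We may assume that $n\geq2$ and that $L$ is large. Consider three cycle types: $(n)$, then $(1,n-1)$, and lastly $(2)$, $(2,n-2)$, or $(2,1,n-3)$, according as $n=2$, $n$ is odd, or $n\geq4$ is even. A subgroup of $S_n$ containing all three types is doubly transitive and contains a transposition, so it equals $S_n$.

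Fix one of the types. For every odd prime $p$, a proportion $\pi_p\gg1/n$ of the monic polynomials of degree $n$ over $\FF_p$ are squarefree with this factorization type. Let $N$ be the number of odd primes $p\leq L^{1/4}$, let $S$ count those for which $f\bmod p$ is such a polynomial, and let $\mu=\sum_p\pi_p\gg N/n$. For any two of these primes $p$ and $q$, the law of $f\bmod pq$ is within $npq/L\leq nL^{-1/2}$ of the uniform law in total variation. Hence $\EE(S-\mu)^2\ll\mu+N^2nL^{-1/2}$, and
\[
    \PP(S=0)\ll\frac nN+\frac{n^3}{\sqrt L}\ll L^{-1/5}\log L\ll(nL)^{-1/6}.
\]
If $S>0$, then $G_f$ contains an element of the given type, by Dedekind's theorem. Summing over the three types finishes the proof. \qed

\end{document}
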